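\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}
\def\Xt{\widetilde{X}}
\def\Xh{\widehat{X}}
\def\Mb{\breve{M}}
\def\CPb{\overline{\mathbb{CP}}{}^2}
\def\co{\colon}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\title{The Rokhlin invariant of a homotopy $S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

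\begin{document}

\begin{abstract}
We prove that every smooth homotopy $S^1\times S^3$ has Rokhlin invariant zero. We also prove that a homology cobordism between homology spheres of Rokhlin invariant one carries an irreducible $SU(2)$-representation, and so is never simply connected. These are four-dimensional versions of Casson's theorem on homotopy $3$-spheres. The proof cuts a spin $4$-manifold out of a moduli space of instantons, and computes one of its characteristic numbers using Floer homology.
\end{abstract}

\maketitle

\section{Introduction}

The Rokhlin homomorphism $\mu\co\Theta^3_\Z\to\Z/2\Z$ is the oldest invariant of homology cobordism. Gauge theory has since shown that $\Theta^3_\Z$ is very large. It has a $\Z^\infty$-subgroup \cite{Furuta, FS}, a $\Z$-summand \cite{Froyshov} and, by the work of Dai-Hom-Stoffregen-Truong \cite{DHST}, a $\Z^\infty$-summand. It is not generated by graph manifolds \cite{MNT}. Two theorems describe what the condition $\mu(Y)=1$ forces on $Y$. Manolescu \cite{Manolescu} showed that $Y\#Y$ bounds no homology ball. Casson \cite{AM} showed that $\pi_1(Y)$ has an irreducible $SU(2)$-representation.

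It has long been asked whether Casson's theorem persists in dimension four. Let $X$ be a smooth homology $S^1\times S^3$ whose infinite cyclic cover $\Xt$ has the homology of $S^3$. A \emph{cross-section} is a closed smooth hypersurface $\Sigma\subset\Xt$ which divides $\Xt$ into neighborhoods of its two ends. It inherits a spin structure from $\Xt$, and the Rokhlin invariant of $X$ is
\[
\rho(X)=\sigma(Q)/8 \bmod 2,
\]
where $Q$ is any compact spin $4$-manifold with spin boundary $\Sigma$. Compact pieces of $\Xt$ have signature zero, so the choice of $\Sigma$ is immaterial. High-dimensional surgery theory predicts a homotopy $S^1\times S^3$ with $\rho=1$. Deciding whether it exists has been a central goal of the work of Furuta-Ohta \cite{FO}, Ruberman-Saveliev \cite{RSsurvey} and Mrowka-Ruberman-Saveliev \cite{MRS}. We show that it does not.

\begin{theorem}\label{thm:main}
If a closed smooth $4$-manifold $X$ is homotopy equivalent to $S^1\times S^3$, then $\rho(X)=0$.
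\end{theorem}

The same argument gives a result on homology cobordisms. Casson's theorem is the case of a product.

\begin{theorem}\label{thm:cob}
Let $W$ be a smooth homology cobordism between integer homology spheres of Rokhlin invariant one. Then $\pi_1(W)$ has an irreducible $SU(2)$-representation.
\end{theorem}

Questions about the fundamental groups of homology cobordisms go back to Akbulut \cite[Problem 4.49]{Kirby}. Taubes \cite{Taubes87} ruled out simply connected homology cobordisms from $Y$ to itself when $Y$ bounds a simply connected $4$-manifold with a nonstandard definite form. Daemi \cite{Daemi} and Nozaki-Sato-Taniguchi \cite{NST} did so when the Fr{\o}yshov invariant of $Y$, or one of their filtered refinements, is nontrivial. These hypotheses do not follow from $\mu(Y)=1$. For example, they fail for $\Sigma(2,3,7)$, which bounds simply connected definite manifolds of both signs. Theorem~\ref{thm:main} would also follow from the conjecture that the Furuta-Ohta invariant reduces to $\rho$ modulo two. That conjecture has been verified for special families, such as mapping tori of finite-order diffeomorphisms \cite{RSmapping}; see also \cite{LRS}.

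Our starting point is Donaldson's use of the charge-one moduli space as a cobordism \cite{D83}, together with Taubes's observation that a long piece of $\Xt$ behaves like $\R\times S^3$ \cite{Taubes87}. We place such a piece inside a definite cobordism. The instantons centered halfway along it form a compact $4$-manifold $Z$, whose boundary is a cross-section $\Sigma$. We show that $Z$ is spin. The Rokhlin invariant of $\Sigma$ is then determined by the relative Pontryagin number of the basepoint bundle over $Z$.

The main difficulty is to compute this number. Donaldson's argument would do so if $\Sigma$ had a definite filling, but there need not be one. We instead connect both $\Sigma$ and $S^3$ to a third homology sphere by definite cobordisms, and compare the two moduli spaces. They differ by a term in Floer homology. We recognize this term as a difference of two traces, and show that it vanishes using Fr{\o}yshov's nilpotence theorem \cite{Froyshov} and Floer's exact triangle.

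From now on, $X$ denotes an oriented manifold of one of the following two types:
\begin{enumerate}
\item[(A)] a smooth homotopy $S^1\times S^3$;
\item[(B)] the double of a homology cobordism $W$ between homology spheres, where $\pi_1(W)$ has no nontrivial $SU(2)$-representation.
\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:cob}]
A nontrivial $SU(2)$-representation of a perfect group is irreducible, so it suffices to show that $\rho(X)=0$ in both cases. Theorem~\ref{thm:bundle} provides a spin filling $Q$ of a cross-section, closed spin $4$-manifolds $B$ and $\Xh$, and an $SU(2)$-bundle $\E$ over $B\times\Xh$ with
\[
c_2(\E)^2[B\times\Xh]=-\tfrac32\,\sigma(Q).
\]
The Dirac operator of this spin $8$-manifold, twisted by $\E-\C^2$, has index
\[
\Big(\tfrac1{12}\,c_2(\E)^2+\tfrac1{24}\,c_2(\E)\,p_1(B\times\Xh)\Big)[B\times\Xh].
\]
The index is even, since spinors in dimension eight are real and $\E$ is quaternionic. By Rokhlin's theorem, $p_1$ is divisible by $48$ on $\Xh$ and on each component of $B$. The second term is therefore even. Hence so is the first, which equals $-\sigma(Q)/8$.
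\end{proof}

\subsection*{Organization}
Section~\ref{sec:2} collects the gauge theory that we quote. Section~\ref{sec:3} contains the trace argument. In Section~\ref{sec:4} we find a convenient cross-section and set up relative Pontryagin numbers. We construct $Z$ and compute its Pontryagin number in Section~\ref{sec:5}, and we construct $\E$ in Section~\ref{sec:6}. Section~\ref{sec:7} gives some consequences and questions.

\section{Instanton Floer Homology}\label{sec:2}

We use the compactness, transversality, gluing and orientation theory of instantons as presented in \cite{DK} and \cite[Chapters 3--5]{Dbook}.

A \emph{definite cobordism} $W\co Y\to Y'$ is a connected, negative definite cobordism between homology spheres with $H_1(W;\Z)=0$. We allow $b_2(W)=0$, and we allow $Y$ to be empty. Let $W^*$ be the result of attaching cylindrical ends, with the incoming end drawn on the left. We write $\theta$ for the trivial $SU(2)$-connection, and call $\kappa(A)=\frac1{8\pi^2}\int\tr(F_A^2)$ the \emph{energy} of $A$.

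\subsection{The collar and perturbations}

The \emph{standard family} of $SO(3)$-bundles on an oriented Riemannian $4$-manifold is parameterized by a point $x$ of the manifold. The bundle indexed by $x$ is the product with fiber $\Lambda^-_x$ on a small ball about $x$, and the product with fiber $\Lambda_x^+$ outside it. The two are glued by the map induced by Clifford multiplication $S_x^-\to S_x^+$ with the radial unit vector.

\begin{theorem}[{Taubes, Donaldson \cite{Taubes82, D83, D86}}]\label{thm:collar}
Let $W$ be a definite cobordism. There is a family of regular instantons on $W^*$, with energy one and trivial limits, which is parameterized diffeomorphically by center and scale $(x,r)\in W^*\times(0,r_0)$. It contains all such instantons which are sufficiently concentrated at a point and close to $\theta$ elsewhere. Over this \emph{collar}, the universal adjoint bundle is isomorphic to the standard family, compatibly with the gauges in which the instantons are close to $\theta$ away from their centers.
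\end{theorem}

The construction is uniform along the ends, because $d^+$ has a bounded right inverse when the ends are homology spheres and $b^+=0$; compare \cite{Taubes87}.

We perturb the Chern-Simons functional by functions of the quantities $w_i$, where each $w_i$ is a trace of holonomy averaged over the parallel loops of a solid torus \cite[Section 5.5]{Dbook}. Fix a sequence $w_1,w_2,\dots$ for which only $\theta$ has all $w_i=2$. We need perturbations which leave the collar alone.

\begin{lemma}\label{lem:pert}
For each homology sphere $Y$ there is a set $\cO=\{|w_i-2|<1/n\text{ for } i\le n\}$ with the following properties.
\begin{enumerate}
\item There are arbitrarily small perturbations vanishing on $\cO$ for which the critical points are nondegenerate and the trajectories of index at most five are regular.
\item On a definite cobordism, one may vary these with time in a compact part of the ends, keeping them zero on $\cO$, so that all solutions of index at most four with an irreducible limit are regular.
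\item Theorem~\ref{thm:collar} holds for the perturbed equations.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n$ large, the closure $\overline\cO$ contains no irreducible flat connection. Consider instantons on $\R\times Y$ with energy one and trivial limits, all of whose slices lie in $\overline\cO$. As $n\to\infty$, every Uhlenbeck limit of their translates is trivial, so their energy bubbles off. For $n$ large they therefore lie in the collar and are regular.

Every other nonconstant trajectory in (1), and every solution in (2), has slices outside $\overline\cO$. Near such a slice the perturbation is unconstrained, and the usual transversality argument applies. In (2) one argues by induction on the energy. Solutions near a regular broken solution are regular, so at each stage only a compact set remains to be perturbed.

For (3), suppose that $A$ is close to $\theta$ outside a very small ball. On each slice, only a small proportion of the loops defining $w_1,\dots,w_n$ meet that ball. Thus all slices of $A$ lie in $\cO$, where the equations are unperturbed.
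\end{proof}

A \emph{solution} will always mean a solution of the perturbed equations. Given $\epsilon>0$, all sufficiently small perturbations have the following property: the energy of a broken trajectory is at least $-\epsilon$, as is the energy of a broken solution on either side of a hypersurface in $W$.

The index of a limit of solutions is the sum of the indices of its pieces, plus three for each break at $\theta$, plus eight for each bubble. A solution with trivial limits has index $8\kappa-3$.

\subsection{The Floer complex}

Write $M(\alpha,\alpha')$ for a space of trajectories and $\Mb(\alpha,\alpha')$ for its quotient by translation. The complex $C(Y)$ is the $\Q$-vector space spanned by the irreducible critical points $\alpha$, graded by $\dim M(\alpha,\theta)$ modulo eight. Its homology is $I(Y)$. Counting isolated points of $\Mb(\alpha,\alpha')$, $\Mb(\alpha,\theta)$ and $\Mb(\theta,\alpha)$ defines, respectively,
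\[
d\co C_i\to C_{i-1},\qquad \delta_1\co C_1\to\Q,\qquad \delta_2\in C_4.
\]
Choose two generic sections of the complexified $SO(3)$ basepoint bundle over the space of irreducible connections on $(-1,1)\times Y$. Counting the points of the four-dimensional spaces $M(\alpha,\alpha')$ at which they are dependent defines $v\co C_i\to C_{i-4}$.

We use the following identities from \cite{Froyshov}; see also \cite[Chapter 7]{Dbook}. With suitable sign conventions,
\begin{equation}\label{eq:dv}
\delta_1d=0,\qquad d\delta_2=0,\qquad (dv-vd)z=-2\delta_1(z)\,\delta_2 .
\end{equation}
A definite cobordism $W\co Y\to Y'$ induces a chain map $\lambda_W\co C(Y)\to C(Y')$. It also defines $D_W\in C_5(Y')$, which counts solutions of index zero with trivial incoming limit. For each cycle $z\in C(Y)$,
\begin{align}
dD_W&=\delta_2-\lambda_W\delta_2,\label{eq:dD}\\
\delta_1\lambda_Wz&=\delta_1z,\label{eq:d1}\\
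\lambda_Wvz&\equiv v\lambda_Wz+2\delta_1(z)D_W \quad\text{modulo boundaries and }\Q\delta_2.\label{eq:lv}
\end{align}
Enlarge $C(Y)$ by a generator $\theta$ with $d\theta=-\delta_2$, and extend $\lambda_W$ by $\theta\mapsto\theta+D_W$. Up to chain homotopy, the extended maps are independent of choices and compatible with composition.

We also allow the outgoing end to be the zero-surgery $Y_0$ on a knot, with its nontrivial $SO(3)$-bundle. There is no trivial connection at that end. Formulas \eqref{eq:dD} and \eqref{eq:lv} and the composition law then hold, with the same proofs, after omitting the outgoing $\theta$ and $\delta_2$.

\begin{theorem}[{Floer; see \cite{BD, Scaduto}}]\label{thm:triangle}
Let $Y_{-1}$ and $Y_0$ be surgeries on a knot in a homology sphere $Y$. The two-handle cobordisms induce an exact sequence $I(Y)\to I(Y_{-1})\to I(Y_0)$. Their composite has a $\CPb$ summand on which the bundle has $w_2\neq0$.
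\end{theorem}

\begin{theorem}[{Fr{\o}yshov \cite[Theorem 9 and its proof]{Froyshov}, using \cite{Munoz}}]\label{thm:nil}
The operator $v^2-64$ is nilpotent on $I(Y_0)$, and on the reduced Floer homology of a homology sphere $Y$.
\end{theorem}

We only need the second statement when $\delta_1$ vanishes on cycles and $\delta_2$ is a boundary. In that case the reduced Floer homology is all of $I(Y)$.

\section{Simple Primitives}\label{sec:3}

By \eqref{eq:dv}, the map $v$ need not be a chain map. When $\delta_2$ is a boundary, it can be corrected.

\begin{definition}
A \emph{primitive} on $Y$ is an element $b\in C_5(Y)$ with $db=\delta_2$. It defines a chain map
\[
v_bz=vz+2\delta_1(z)\,b .
\]
We call $b$ \emph{simple} if $v_b^2-64$ is nilpotent on $I(Y)$.
\end{definition}

Adding a boundary to $b$ does not change the action of $v_b$ on homology. For a cobordism $W$, put
\[
W_*b=\lambda_Wb+D_W.
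\]
If $W$ is definite, this is a primitive by \eqref{eq:dD}. The operation is compatible with composition modulo boundaries, because $\theta+b$ is a cycle in the enlarged complex.

\begin{lemma}\label{lem:trace}
If $b$ and $b'$ are simple primitives on $Y$, then $\delta_1v(b-b')=0$.
\end{lemma}

\begin{proof}
We have $\delta_1b=0$ for degree reasons. Thus $v_b^2-v^2$ is the sum of the maps $z\mapsto 2\delta_1(z)vb$ and $z\mapsto2\delta_1(vz)b$. Each is supported in an odd degree and has trace $2\delta_1vb$. Taking supertraces on $C(Y)$ gives
\[
\str(v_b^2)=\str(v^2)-4\,\delta_1vb .
\]
The left-hand side can be computed on homology, where it equals $64\,\chi(I(Y))$. The same holds for $b'$.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $W\co Y\to Y_{-1}$ be the trace of $(-1)$-surgery on a knot. If $b$ is a simple primitive on $Y$, then $b'=W_*b$ is simple.
\end{lemma}

\begin{proof}
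Since $\delta_2$ is a boundary in $C(Y_{-1})$, formulas \eqref{eq:d1} and \eqref{eq:lv} give $\lambda_Wv_b=v_{b'}\lambda_W$ on homology.

Let $W'\co Y_{-1}\to Y_0$ be the next cobordism in Theorem~\ref{thm:triangle}. For a cycle $z$, formula \eqref{eq:lv} gives
\[
\lambda_{W'}v_{b'}z\equiv v\lambda_{W'}z+2\delta_1(z)\,W'_*b'
\]
modulo boundaries. We claim that $W'_*b'$ is a boundary. It is homologous to $(W\cup W')_*b$. Stretch the neck of the $\CPb$ summand of $W\cup W'$. Instantons on that summand have index at least $-1$. Solutions on the other side are irreducible, since their limits on $Y_0$ are, and so have index at least zero. The break contributes three. For a long neck there are therefore no solutions of index zero, whether the incoming limit is irreducible or trivial. This proves the claim.

The maps in the exact sequence $I(Y)\to I(Y_{-1})\to I(Y_0)$ thus intertwine $v_b$, $v_{b'}$ and $v$. The lemma now follows from Theorem~\ref{thm:nil}.
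\end{proof}

Any homology sphere $Y$ is surgery on a link $L_+\cup L_-$ with vanishing linking numbers, where $L_\pm$ has framings $\pm1$. Let $Y'$ be surgery on $L_-$ alone. A $(+1)$-surgery is undone by a $(-1)$-surgery, so $Y'$ is obtained from each of $S^3$ and $Y$ by a sequence of $(-1)$-surgeries on knots. We obtain definite cobordisms
\begin{equation}\label{eq:PU}
P\co\emptyset\to Y',\qquad U\co Y\to Y'.
\end{equation}
Both have diagonal intersection forms. Moreover $P$ is simply connected, and $\pi_1(Y)\to\pi_1(U)$ is onto.

\begin{theorem}\label{thm:algebra}
Suppose that $\delta_1$ vanishes on the cycles of $C(Y)$. Then for every primitive $b$ on $Y$,
\[
\delta_1v\,(U_*b-D_P)=0 .
\]
\end{theorem}

\begin{proof}
On cycles we have $v_b=v$, so $b$ is simple by Theorem~\ref{thm:nil}. By Lemma~\ref{lem:surgery}, so is $U_*b$. Applying the same lemma to the zero primitive on $S^3$ shows that $D_P$ is simple. Now use Lemma~\ref{lem:trace}.
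\end{proof}

\section{Technical Notions}\label{sec:4}

\subsection{Cross-sections}

In case (A), $X$ is homeomorphic to $S^1\times S^3$ \cite[Theorem 10.7A]{FQ}; let $S\subset X$ correspond to $\{\mathrm{pt}\}\times S^3$. In case (B), let $S$ be a boundary component of $W$. In both cases $S$ is a topologically bicollared homology sphere. Its lifts cut $\Xt$ into topological homology cobordisms with no nontrivial $SU(2)$-representations. We call these \emph{blocks}.

To use Floer homology we need a smooth homology sphere. In case (A) we find one after blowing up, by handle trading in the spirit of Casson \cite{Casson} and Freedman-Taylor \cite{FT}.

\begin{lemma}\label{lem:section}
For some $k\geq0$, there is a smooth homology sphere $Y$ dividing $N=\Xt\,\#\,k\CPb$ into neighborhoods $N_\pm$ of its ends, such that $\pi_1(N_\pm)$ have no nontrivial $SU(2)$-representations.
\end{lemma}

\begin{proof}
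In case (B), take $k=0$ and $Y=S$. In case (A), start with a connected cross-section $\Sigma$, with sides $N_\pm$.

We use the following move. Suppose that a knot $\gamma\subset\Sigma$ is nullhomotopic in $N_-$. Choose an immersed disk in $N_-$ bounding it. Blow up all of its double points, and one further point of the disk. (A double point of either sign can be resolved by a copy of $\CPb$.) The disk becomes embedded, and the last exceptional sphere meets it exactly once. Transfer a tubular neighborhood of the disk to $N_+$. This leaves $\pi_1(N_-)$ unchanged, kills $\gamma$ in $\pi_1(N_+)$, and changes $\Sigma$ by an integral surgery on $\gamma$. The move is also available with the sides exchanged.

\emph{Step 1.} Put $G=\pi_1(\Sigma)$ and $G_\pm=\pi_1(N_\pm)$. Consider finite sequences in $G$ in which each term becomes trivial in $G_+$ or in $G_-$ after killing the earlier terms. The elements that occur in such sequences form a normal subgroup $H$, and $G/H$ injects into both groups $G_\pm/\langle\!\langle H\rangle\!\rangle$. Their amalgamated product is a quotient of $\pi_1(\Xt)=1$, so all three groups are trivial. Hence a single sequence contains a generating set of $G$. Represent its terms by disjoint knots and apply the move to each in turn. Both sides are now simply connected.

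\emph{Step 2.} Adding a point to each end makes $N_\pm$ into compact topological manifolds. So $H_2(N_-,\Sigma)$ is finitely generated, free, and dual to $H_2(N_-)$. Represent a basis by generically immersed disks, whose boundaries form a link. These disks have algebraic duals, so their complement in $N_-$ has perfect fundamental group. That group is generated by finitely many conjugates of meridians. By Casson's finger moves \cite[Lecture I]{Casson} we can make these generators commute, so that the complement is simply connected.

Transfer a regular neighborhood of the disks to $N_+$. Now $N_-$ is simply connected, and $\pi_1(N_+)$ is freely generated by double point loops, which can be pushed into $\Sigma$. Each disk closes up to a cycle in $N_+$, so $H_2(N_+)\to H_2(N)$ is onto. The Mayer-Vietoris sequence then gives $H_1(\Sigma)\cong H_1(N_+)$. Thus the double point loops are a basis for the free abelian group $H_1(\Sigma)$.

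\emph{Step 3.} Apply the move to these loops, using disks in $N_-$. Both sides become simply connected. Integral surgery on a basis of $H_1(\Sigma)$ yields a homology sphere whatever the framings, since the meridians are nullhomologous in the link complement.
\end{proof}

The intersection forms of $N_\pm$ are orthogonal summands of a negative definite diagonal form, and so are diagonal.

\subsection{Relative Pontryagin numbers}\label{sec:pont}

Let $\xi$ be an $SO(3)$-bundle over a compact metrizable space $\cN$. A \emph{frame} is an $SU(3)$-trivialization of $\xi\otimes\C$. Since $SU(3)$ is $2$-connected, a frame on a closed subset extends over $\cN$ whenever $\dim\cN\le3$. A frame on a closed subset $\cN'$ refines $p_1(\xi)$ to a compactly supported class on $\cN\setminus\cN'$. We write $p(F)$ for its value on a properly embedded, oriented $4$-manifold $F\subset\cN\setminus\cN'$. If $\cN\setminus\cN'$ is an oriented $5$-manifold with boundary, then
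\begin{equation}\label{eq:stokes}
p\big(\partial(\cN\setminus\cN')\big)=0 .
\end{equation}
We apply this to compactified moduli spaces, where $\cN'$ contains all strata of codimension two or more. We therefore need the manifold structure only along strata of codimension one.

On a closed $4$-manifold, $p_1(\Lambda^+)=2\chi+3\sigma$. Suppose that $F$ is a cobordism from $\Sigma$ to $\Sigma'$, with frames for $\Lambda^+$ along its boundary. By capping off and additivity,
\begin{equation}\label{eq:defect}
p(F)=2\chi(F)+3\sigma(F)+h(\Sigma')-h(\Sigma)\qquad(\xi=\Lambda^+),
\end{equation}
where $h$ depends only on the oriented $3$-manifold and its frame.

Now fix a homology sphere $Y'$. Any moduli space of irreducible solutions with outgoing limit $\theta$ on $Y'$ carries an $SO(3)$-bundle $\xi$, whose fiber is the space of parallel sections of the adjoint bundle of that limit. Parallel transport identifies $\xi$ with the basepoint bundle. It extends over broken solutions, where it is pulled back from the last piece.

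Let $\Mb^+(\alpha,\theta)$ be the compactification by broken trajectories. In dimensions at most four there are no bubbles and no breaks at $\theta$. By induction on dimension, choose frames on all the $\Mb^+(\alpha,\theta)$ of dimension at most three, such that on a broken trajectory the frame is that of its last piece. For $\alpha$ of degree five, this rule frames $\xi$ over the broken trajectories in the four-dimensional space $\Mb^+(\alpha,\theta)$.

\begin{definition}
Define $\beta\co C_5(Y')\to\Q$ by $\beta(\alpha)=p(\Mb(\alpha,\theta))$.
\end{definition}

\begin{lemma}\label{lem:beta}
On cycles, $\beta=\pm\,\delta_1v$.
\end{lemma}

\begin{proof}
Regard a point of $M(\alpha,\theta)$ as a trajectory with a marked time, and compactify by marked broken trajectories. The faces of codimension one are
\[
M(\alpha,\alpha')\times\Mb(\alpha',\theta),\qquad \Mb(\alpha,\alpha')\times M(\alpha',\theta),\qquad \Mb(\alpha,\theta)\times\{+\infty\}.
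\]
In the first, the marked trajectory may be constant. Consider the basepoint bundle at the marked time. On the third face it is $\xi$.

We frame this bundle as follows. When the marked piece lies in a space $M(\alpha',\alpha'')$ of dimension at most three, use the two sections defining $v$, which are independent there. When the mark is at $+\infty$, use the frames chosen above. Extend these choices inductively over the compactified spaces $M(\alpha',\theta)$ of dimension at most three, and use the extensions whenever the marked piece lies in such a space. For $\alpha'$ of degree four we then obtain a number $\gamma(\alpha')=p(M(\alpha',\theta))$.

Let $\alpha$ have degree five. A face of either of the first two kinds is framed throughout, unless its marked factor has dimension four. Thus \eqref{eq:stokes} reads
\[
\pm\,\delta_1v(\alpha)\pm\gamma(d\alpha)\pm\beta(\alpha)=0,
\]
with signs independent of $\alpha$.
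\end{proof}

\section{Instantons on a Long Neck}\label{sec:5}

Fix $Y$ and $N_\pm$ as in Lemma~\ref{lem:section}, and $Y'$, $P$ and $U$ as in \eqref{eq:PU}. Give $\Xt$ a periodic metric. Let $f\co\Xt\to\R$ be a smooth function which increases by one under the deck transformation, and which has $0$ as a regular value.

For a large integer $\ell$, truncate $N_+$ and $N_-$ and glue them by a deck transformation, so that they overlap in a copy of $f^{-1}[-4\ell,4\ell]$. We call this copy the \emph{neck}. The result is a definite cobordism $W_\ell\co Y\to Y$. Put
\[
V=W_\ell\cup U\co Y\to Y'.
\]

\subsection{Energy estimates}

The manifold $V^*$ is a chain of blocks of $\Xt$, unit cylinders along the ends, and two connecting pieces. We call all of these blocks. They have finitely many isometry types, independent of $\ell$, and only the cylinders can carry nontrivial flat connections. The same is true of $W_\ell^*$.

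We say that $A$ is \emph{nearly trivial} on a union of blocks if, on a neighborhood of each, it is gauge equivalent to a connection form below a fixed small bound. We choose the bound so that any two such gauges differ by a map close to a constant, and so that slices along the ends lie in $\cO$.

\begin{lemma}\label{lem:energy}
There is a constant $0<c<1/10$ with the following properties. Put $\epsilon=c/4$. Take $\ell$ sufficiently large, and then take the perturbations sufficiently small. Let $A$ be a possibly broken solution on $V^*$ or $W_\ell^*$.
\begin{enumerate}
\item Suppose that $A$ has energy less than $c$ to the left of $f^{-1}(-2\ell)$. Then $A$ is nearly trivial to the left of $f^{-1}(-3\ell)$, is unbroken on the left, and has trivial incoming limit. The same holds on the right.
\item If $A$ has an irreducible limit, then $\kappa(A)>0$.
\item If $\kappa(A)\leq1$, then each of $[-2\ell,-\ell]$ and $[\ell,2\ell]$ contains an integer $t$ such that the Chern-Simons invariant of $A$ on $f^{-1}(t)$ is within $\epsilon$ of $0\in\R/\Z$.
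\end{enumerate}
\end{lemma}

\begin{proof}
By Uhlenbeck compactness, a solution with small energy near a block is close to a flat connection there, provided that the perturbation is small. On a block other than a cylinder, the flat connection is trivial. It remains trivial along the ends by continuity, since $\theta$ is isolated and nondegenerate on a homology sphere. This proves (1), with $c$ independent of $\ell$. A solution with an irreducible limit thus has energy at least $c-\epsilon$, which gives (2).

For (3), the energy density is nonnegative on the neck, and its integral there is at most two. If $\ell$ is large, each of the two intervals therefore contains a long run of blocks with very little energy. There $A$ is as close to $\theta$ as we please.
\end{proof}

We fix such an $\ell$. The first part of the next proof is the filtration argument of \cite{Daemi, NST}.

\begin{lemma}\label{lem:equal}
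We have $\beta(D_V)=\beta(D_P)$.
\end{lemma}

\begin{proof}
For a generator $\alpha$ of degree $i\in\{1,\dots,8\}$, let $E(\alpha)\in\R$ be the energy of a connection on the cylinder from $\alpha$ to $\theta$ of index $i$. On a definite cobordism, a solution of index zero from $\alpha$ to $\alpha'$ has energy $E(\alpha)-E(\alpha')$. One from $\theta$ to $\alpha'$ has energy $1-E(\alpha')$.

Write $\lambda=\lambda_{W_\ell}$. By Lemma~\ref{lem:energy}(2), $\lambda$ strictly lowers $E$, and so is nilpotent. By \eqref{eq:d1}, $\delta_1$ vanishes on the cycles of $C(Y)$. By \eqref{eq:dD},
\[
b=\sum_{i\ge0}\lambda^iD_{W_\ell}
\]
is a primitive. It is supported on generators with $E<1$. Apply Theorem~\ref{thm:algebra} to the primitive $(W_\ell)_*b$, and then Lemma~\ref{lem:beta}. This gives
\[
\beta(\lambda_Vb+D_V-D_P)=0 .
\]

It remains to show that $\beta(\lambda_Vb)=0$. If not, there is a solution $A$ of index zero on $V^*$ from $\alpha$ to $\alpha'$, where $E(\alpha)<1$ and $\beta(\alpha')\ne0$. The second condition gives a trajectory of index five from $\alpha'$ to $\theta$, and so $E(\alpha')\geq-\epsilon$. In fact $E(\alpha')>0$, since a nonconstant trajectory ending at $\theta$ has energy bounded below by a positive constant. Hence $\kappa(A)<1$. Let $t$ be an integer given by Lemma~\ref{lem:energy}(3), and let $e_-$ and $e_+$ be the energies of $A$ to the left and right of $f^{-1}(t)$. By Lemma~\ref{lem:energy}(1), both are at least $c$. The numbers
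\[
1-E(\alpha)+e_-\qquad\text{and}\qquad e_++E(\alpha')
\]
therefore exceed $c$ and add up to one. But each is within $\epsilon$ of an integer, which is a contradiction.
\end{proof}

Now let $A$ be a possibly broken solution on $V^*$ with energy one and trivial limits. Let $e_A(t)$ be its energy to the left of $f^{-1}(t)$. This is nondecreasing in $t$, and lies in $[-\epsilon,1+\epsilon]$. We measure the position of $A$ by
\[
\tau(A)=\frac1{2\ell}\int_{-\ell}^{\ell}e_A(t)\,dt .
\]

\begin{lemma}\label{lem:position}
If $\tau(A)\le3/4$, then $A$ is nearly trivial and unbroken to the left of $f^{-1}(-3\ell)$. If $\tau(A)\ge1/4$, the same holds to the right of $f^{-1}(3\ell)$.
\end{lemma}

\begin{proof}
In the first case $e_A(-\ell)\le3/4$. By Lemma~\ref{lem:energy}(3), $e_A(t)$ is within $\epsilon$ of an integer for some $t\in[-2\ell,-\ell]$. That integer must be zero, so Lemma~\ref{lem:energy}(1) applies. The second case is symmetric.
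\end{proof}

Choose lifts $S_-\subset f^{-1}(-4\ell,-3\ell)$ and $S_+\subset f^{-1}(3\ell,4\ell)$ of $S$. The diagonal lattice $H_2(V)$ is the sum of its parts to the left of $S_-$ and to the right of $S_+$. Let $k_V$ be the rank of the right-hand part, and let $k_P=b_2(P)$.

\subsection{The five-dimensional moduli spaces}

For $N=P$ or $V$, let $M_N$ be the moduli space of solutions on $N^*$ with energy one and trivial limits. For $N=V$ we keep only the part where $\tau\le3/4$. Neither manifold has a nontrivial flat connection. For small perturbations, $\theta$ is therefore the only solution with trivial limits and energy at most zero.

Consider a limit of a sequence in $M_N$. By Lemma~\ref{lem:position}, it is unbroken on the left. Its piece on $N^*$ has nonnegative index unless it is $\theta$, which has index $-3$. Each nonconstant trajectory has positive index, and the total index is five. This leaves three possibilities for a sequence with no convergent subsequence:
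\begin{itemize}
\item There is one bubble and the rest of the limit is trivial. The sequence then enters the collar.
\item The piece on $N^*$ has an irreducible limit $\alpha$, and is followed by a point of $\Mb^+(\alpha,\theta)$.
\item The piece on $N^*$ is $\theta$, and is followed by a possibly broken trajectory from $\theta$ to $\theta$ of energy one.
\end{itemize}
In each case the sequence eventually consists of regular points, by Lemma~\ref{lem:pert} and because $b^+(N)=0$. As in \cite{D83}, a small perturbation supported near a compact set now makes $M_N$ a smooth $5$-manifold, except for a cone on $\mathbb{CP}^2$ at each reducible. We take it small enough that the conclusions of Lemma~\ref{lem:position} persist.

There is one reducible solution of energy one for each pair $\pm e\in H^2(N)$ with $e^2=-1$. Such a class vanishes on any region where the solution is nearly trivial. By Lemma~\ref{lem:position}, exactly $k_V$ of the reducibles on $V^*$ lie in $M_V$, and all of these have $\tau<1/4$. So does every solution which is broken on the right.

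Remove from $M_N$ the open cones and the part of the collar below a fixed small scale. For $N=V$, choose $T$ near $1/2$ which is a regular value of $\tau$ on the remaining manifold and on its boundary. Keep only the part where $\tau\le T$, and define
\[
Z=\tau^{-1}(T).
\]
This is a compact $4$-manifold. On the collar, $\tau$ is close to $(\ell-f(x))/2\ell$ when the center $x$ has $|f(x)|\le\ell$, and close to $0$ or $1$ otherwise. The center map therefore identifies $\partial Z$ with a cross-section
\[
\Sigma\subset f^{-1}[-\ell/10,\ell/10].
\]
Let $F$ be the region between $\Sigma$ and $S_+$.

After adding broken solutions, we have a compact space. Outside a finite union of strata of dimension at most three, it is an oriented $5$-manifold whose boundary consists of the following faces:
\begin{enumerate}
\item[(i)] the collar face $C_N$, which is the interior of $P$, or of the part of $V$ to the right of $\Sigma$;
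\item[(ii)] the links of the $k_N$ reducibles;
\item[(iii)] the interior of $Z$, when $N=V$;
\item[(iv)] the products $M(N,\alpha)\times\Mb(\alpha,\theta)$ of dimension four, where $M(N,\alpha)$ consists of the solutions on $N^*$ from $\theta$ to $\alpha$;
\item[(v)] the four-dimensional space $\Mb(\theta,\theta)$ for $Y'$, with its collar truncated at the same scale.
\end{enumerate}
In (v) the gluing is unobstructed, and the gluing parameter is absorbed by the stabilizer of the trivial connection on $N^*$. Faces (i) and (v) meet along a copy of $Y'$. By Theorem~\ref{thm:collar}, $\xi\cong\Lambda^+$ on the closure of $C_N$.

Frame $\xi$ along $Y'$ and $\Sigma$ by fixed frames for $\Lambda^+$. On a broken solution whose last piece lies in a space $\Mb(\alpha,\theta)$ of dimension at most three, use the frame of Section~\ref{sec:pont}. This frames $\xi$ on every stratum of dimension at most three. We orient the boundary so that $C_N$ has the orientation of $N$.

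\begin{theorem}\label{thm:pZ}
We have $p(Z)=2-2\chi(F)+h(\Sigma)$.
\end{theorem}

\begin{proof}
We apply \eqref{eq:stokes}. A face (iv) contributes only when $M(N,\alpha)$ is zero-dimensional, so these faces together give $\pm\beta(D_N)$. Face (v) gives a number $\pm n$, where $n$ depends only on the choices made on $Y'$.

Both signs are the same for $P$ and $V$. Indeed, the orientations in \eqref{eq:dD} are defined by comparing solutions on $N^*$ with those on $\R\times Y'$, by gluing the latter to the trivial connection on $N^*$. For these orientations, the signs of (iv) and (v) do not depend on $N$. Nor does the sign of the collar, which is connected and runs into the outgoing end.

On the link of a reducible, $\xi$ is the sum of a real line and the Hopf bundle, so $p=\pm1$. By Donaldson's comparison of orientations \cite{D87} and excision, the sign relative to the collar is universal. We can therefore find it on the closed manifold $\CPb$, where the moduli space is a single cone. There the basepoint bundle has $p_1=2\chi+3\sigma-4=-1$ on the collar; the term $-4$ arises when the center meets the basepoint. So each link contributes $+1$. Altogether,
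\begin{equation}\label{eq:count}
p(C_N)+k_N+p(Z)\pm\beta(D_N)\pm n=0,
\end{equation}
where the term $p(Z)$ is omitted for $N=P$.

By \eqref{eq:defect},
\[
p(C_P)=2-k_P+h(Y'),\qquad p(C_V)=2\chi(F)-k_V+h(Y')-h(\Sigma).
\]
Subtract the two instances of \eqref{eq:count} and use Lemma~\ref{lem:equal}.
\end{proof}

\section{Spin Structures and the Bundle $\E$}\label{sec:6}

Let $R\subset\Xt$ be the region between $S_-$ and $S_+$. Every closed spin $3$-manifold bounds, so a neighborhood of $R$ embeds in a closed connected spin $4$-manifold
\[
\Xh=\Xh_-\cup_{S_-}R\cup_{S_+}\Xh_+ .
\]
After spin surgeries on loops in $\Xh_\pm$, we may assume that $H_1(\Xh;\Z)=0$. Then $H_2(\Xh)=H_2(\Xh_-)\oplus H_2(\Xh_+)$. Put
\[
Q=F\cup\Xh_+,\qquad B=Z\cup_\Sigma Q.
\]
Thus $Q$ is a smooth spin filling of $-\Sigma$, and $B$ is a closed oriented $4$-manifold.

The next lemma uses the real determinant line of the Dirac operator, as in \cite{D86}.

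\begin{lemma}\label{lem:lift}
Let $K$ be a finite complex, and let $\mathfrak g$ be an $SO(3)$-bundle over $K\times\Xh$. Suppose that on each $\{k\}\times\Xh$ it lifts to an $SU(2)$-bundle with $c_2=1$. Then $\mathfrak g$ lifts to an $SU(2)$-bundle.
\end{lemma}

\begin{proof}
Cover $K$ by small open sets $K_i$, and choose lifts $E_i$ over $K_i\times\Xh$. Since $H_1(\Xh)=0$, these are locally isomorphic over $K_i\cap K_j$, by isomorphisms which are unique up to sign. The Dirac operator twisted by $E_i$ is real, and its index $-1-\sigma(\Xh)/4$ is odd. The automorphism $-1$ of $E_i$ therefore acts by $-1$ on the real determinant line $L_i$. It acts trivially on $E_i\otimes L_i$, so these bundles glue.
\end{proof}

Let $K$ be the part of $M_V$ where $1/4\le\tau\le3/4$, with the collar truncated as before. It is compact and contains $Z$; by adjusting its endpoints slightly we may assume that it is a manifold with corners. By Lemma~\ref{lem:position}, the solutions in $K$ are nearly trivial outside $f^{-1}[-3\ell,3\ell]$.

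On each block in that region, a choice of frame at one point determines a nearly trivial gauge up to a map close to the identity. We patch these gauges along the chain of blocks, and over $K$, by partitions of unity. This identifies the universal adjoint bundle over each side with a bundle pulled back from $K$, compatibly with the flat trivialization at infinity. Both of these bundles are isomorphic to $\xi$. We may therefore restrict the universal bundle to $K\times R$ and extend it by pullback to an $SO(3)$-bundle $\mathfrak g$ over $K\times\Xh$.

\begin{lemma}\label{lem:spin}
The manifold $B$ is spin.
\end{lemma}

\begin{proof}
Applying Lemma~\ref{lem:lift} to $\mathfrak g$ shows that $w_2(\xi)=0$ on $K$.

Let $\cD_A=d_A^*+d_A^+$, acting on exponentially decaying forms on $V^*$. The tangent bundle $TK$ is the index bundle of this family. Since $b_1(V)=b^+(V)=0$, the corresponding family for the trivial connection has index $-\xi$. Thus
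\[
TK+\xi=\ind\cD_A-\ind(\cD_\theta\otimes\xi)\in KO(K),
\]
where $\cD_\theta$ denotes the untwisted operator. After a homotopy, the two families on the right agree outside a compact subset of the interior of $R$. By excision for families \cite[Section 7.1]{DK}, we may replace $V^*$ by $\Xh$ without changing their difference. We may also replace $d^*+d^+$ by any real elliptic operator on $\Xh$ with the same symbol near $R$.

Near $R$ the bundle $S^+$ has a nowhere vanishing section. This identifies $\Lambda^1$ with $S^-$ and $\Lambda^0\oplus\Lambda^+$ with $S^+$, and carries the symbol of $d^*+d^+$ to that of the Dirac operator. Hence $TK+\xi$ is the index of the Dirac operator of $\Xh$ twisted by the real virtual bundle $\mathfrak g-\xi$. This index is a difference of quaternionic bundles, and so has $w_1=w_2=0$. It follows that $K$ is spin.

A spin structure on $K$ induces spin structures on $Z$ and on the collar face of $K$, which agree along $\Sigma$. That face contains $f^{-1}[-\ell/3,\ell/3]$, and so contains a union of consecutive blocks with $\Sigma$ in its interior. This union has a unique spin structure. The spin structures induced on $\Sigma$ by $Z$ and by $Q$ therefore agree.
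\end{proof}

We can now prove the result used in the introduction.

\begin{theorem}\label{thm:bundle}
The manifolds $B$ and $\Xh$ are spin, and there is an $SU(2)$-bundle $\E$ over $B\times\Xh$ with $c_2(\E)^2[B\times\Xh]=-\frac32\sigma(Q)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:collar}, $\mathfrak g$ is the standard family over $\Sigma\times\Xh$. Extend it from $Z\times\Xh$ to $B\times\Xh$ by using the standard family over $Q\times\Xh$. Let $\E$ be a lift given by Lemma~\ref{lem:lift}.

Extend $\xi$ from $Z$ to $B$ by using $\Lambda^+$ over $Q$. Write $m=b_2(\Xh_+)$, so that $\chi(Q)=\chi(F)+1+m$. By Theorem~\ref{thm:pZ} and \eqref{eq:defect},
\begin{equation}\label{eq:pB}
p_1(\xi)[B]=p(Z)+2\chi(Q)+3\sigma(Q)-h(\Sigma)=4+2m+3\sigma(Q).
\end{equation}

We compute the rational K\"unneth components of $c_2(\E)$. Since $b_1(\Xh)=0$, there are three. The component of type $(0,4)$ is the fundamental class of $\Xh$, because the bundles have charge one.

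Over $B\times\Xh_-$, the adjoint bundle of $\E$ is pulled back from $B$. Over $B\times\Xh_+$, it is the pullback of $\xi$, modified by Clifford multiplication along the diagonal $\Delta$ of $\Xh_+\subset Q$. On the latter region we therefore have
\[
c_2(\E)=-\tfrac14\,p_1(\xi)\times1+\mathrm{PD}[\Delta].
\]
Restrict to $B\times\{x_0\}$ for a point $x_0\in\Xh_+$. By \eqref{eq:pB}, the component of type $(4,0)$ has integral
\[
\nu=1-\tfrac14\,p_1(\xi)[B]=-\tfrac12m-\tfrac34\sigma(Q).
\]

Finally, let $e_1,\dots,e_m$ be a basis of $H_2(\Xh_+)$, and let $e^1,\dots,e^m$ be the dual basis for the intersection form. The component of type $(2,2)$ is $\sum_i\mathrm{PD}_B(e_i)\times\mathrm{PD}_{\Xh}(e^i)$. Its square is $\sum_{i,j}(e_i\cdot e_j)(e^i\cdot e^j)=m$. Hence
\[
c_2(\E)^2[B\times\Xh]=2\nu+m=-\tfrac32\,\sigma(Q).\qedhere
\]
\end{proof}

\section{Examples and further discussion}\label{sec:7}

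\subsection{Examples and consequences}

We first note that simplicity is a genuine restriction on a primitive.

\begin{example}
Let $Y'$ be the Poincar\'e sphere. It bounds both the trace $P$ of $(-1)$-surgery on the left-handed trefoil and the negative definite $E_8$ plumbing $N$. Formula \eqref{eq:count} applies to $N$, with no reducibles and with $p(C_N)=2-8+h(Y')$. Thus $\beta(D_N-D_P)=\pm8$. By Lemmas~\ref{lem:trace} and \ref{lem:beta}, the primitive $D_N$ is not simple.
\end{example}

Inverses exist in $\Theta^3_\Z$ because $Y\#-Y$ bounds a homology ball. When $\mu(Y)=1$, this relation cannot be realized by a simply connected manifold.

\begin{corollary}
If $\mu(Y)=1$, then $Y\#-Y$ bounds no smooth contractible $4$-manifold.
\end{corollary}

\begin{proof}
Attaching a three-handle along the connected sum sphere would give a simply connected homology cobordism from $Y$ to itself.
\end{proof}

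\begin{corollary}
Every smooth homotopy $S^1\times S^3$ is smoothly $s$-cobordant to $S^1\times S^3$.
\end{corollary}

\begin{proof}
Choose a homeomorphism from $X$ to $S^1\times S^3$. The only obstruction to smoothing its mapping cylinder relative to the boundary is a Kirby-Siebenmann class in $H^3(S^1\times S^3;\Z/2\Z)\cong H^3(\Xt;\Z/2\Z)$. Cap off one half of $\Xt$ by a spin filling $Q$ of a cross-section, and add a point at infinity. The obstruction is the Kirby-Siebenmann invariant of the resulting closed topological spin manifold. By \cite[Proposition 10.2B]{FQ}, this is $\sigma(Q)/8=\rho(X)=0$ modulo two.
\end{proof}

\begin{corollary}
Suppose that the complement of a smooth $2$-knot in $S^4$ has fundamental group $\Z$. Then every Seifert hypersurface, capped off and given its induced spin structure, has Rokhlin invariant zero.
\end{corollary}

\begin{proof}
Surgery on the knot gives a homotopy $S^1\times S^3$, and the capped hypersurface lifts to a cross-section.
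\end{proof}

\subsection{Concluding remarks}

The Furuta-Ohta invariant counts irreducible flat connections, and so vanishes for the manifolds considered here. Our theorems therefore confirm the conjectured congruence with $\rho$ for these manifolds. They do not prove it in general. When $\Xt$ has irreducible flat connections, energy need not be localized along the neck, and Lemma~\ref{lem:energy} fails.

The classes in $\Theta^3_\Z$ having a representative with a simply connected homology cobordism to itself form a subgroup. By Theorem~\ref{thm:cob}, this subgroup lies in the kernel of $\mu$. We do not know whether it is trivial, or whether the homomorphisms to $\Z$ constructed in \cite{DHST} vanish on it.

\end{document}
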